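\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\hn}{\mathcal H^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\R^{d\times d}_{\rm sym}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{center}
{\Large\bf Phase-field approximation of brittle fracture\\[1mm] with non-interpenetration in higher dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that phase-field models of brittle fracture with a volumetric-deviatoric, purely deviatoric, or spectral splitting of the elastic energy $\Gamma$-converge, in every dimension $d\ge3$, to Griffith's energy with the corresponding constraint on the crack opening. As in the planar theorem of Chambolle, Conti, and Francfort, displacements obey a uniform bound. The main difficulty is to erase small cracks without creating interpenetration elsewhere. We achieve this by a Flux Transfer Theorem, which rests on a Korn inequality valid outside a set of small perimeter. We also show that the bound cannot be dropped: without it, the first two models lose the constraint in the limit.
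\end{abstract}

\tableofcontents

\section{Introduction}

In Griffith's theory, as formulated in \cite{FM}, the equilibrium of a brittle body results from the balance between stored elastic energy and the area of the crack. For small strains this leads to the functional
\begin{equation}\label{eq:griffith}
\int_\Omega\psi(e(u))\,dx+\hn(J_u),
\end{equation}
where $e(u)$ is the strain of the displacement $u$ and the jump set $J_u$ represents the crack. This energy does not distinguish tension from compression, so the lips of a crack may pass through each other. To exclude this, one requires
\begin{equation}\label{eq:noninter}
[u]\cdot\nu_u\ge0\qquad\text{on }J_u .
\end{equation}

\subsection*{Approximation results for brittle fracture}

Computations are usually based on a regularization of \eqref{eq:griffith}, introduced in \cite{BFM} after \cite{AT}, in which a phase field $v$ degrades the stiffness near the crack. Its $\Gamma$-convergence was proved in \cite{Ch} for bounded displacements, and in increasing generality in \cite{Iur,CC}.

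In order to account for \eqref{eq:noninter}, Amor, Marigo, and Maurini \cite{AMM} split the energy as $\psi=\psi_++\psi_-$ and let the phase field act only on $\psi_+$, the part due to shear and expansion. Other widely used splittings are the deviatoric one of \cite{LRC} and the spectral and no-tension ones of \cite{MWH,FRC}. The closest result to ours is due to Chambolle, Conti, and Francfort \cite{CCF}. They proved that \emph{in the plane}, and for bounded displacements, the model of \cite{AMM} converges to \eqref{eq:griffith} under the constraint \eqref{eq:noninter}. To our knowledge the three-dimensional case has remained open.

\subsection*{Challenges in higher dimensions}

The problem lies in the upper bound. A displacement of finite energy may have infinitely many tiny cracks. A phase field cannot resolve all of them at an acceptable cost, so almost all have to be erased. In the plane, small cracks can be enclosed by curves which avoid the jump set \cite{CFI}, and one may work inside these curves.

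For $d\ge3$ there are no such enclosing surfaces. A crack of very small area may cut out a long thin rod, which slides along its axis and carries volume from one part of the body to another. If we erase the rod, this volume is left behind as interpenetration. The defect is small in $L^1$, but it has to be removed in $L^2$, since $\psi_-$ is never degraded.

\subsection*{The present paper}

Our main result, Theorem \ref{th:main}, establishes $\Gamma$-convergence in every dimension $d\ge3$ for all the splittings named above.

The starting point is the idea by which Friedrich and Solombrino \cite{FS} prove their Jump Transfer Lemma. On small cubes, a displacement obeys a scale invariant Korn inequality outside an exceptional set whose \emph{perimeter} is controlled by the crack, and the cubes with too much crack are few. They work with a refinement of the planar inequality of \cite{Fr}; we use the $d$-dimensional inequality of \cite{CCS}. In \cite{FS} the control on the perimeter serves to move a jump set. Here it serves to move a \emph{flux}.

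Slicing the exceptional set shows that the volume crossing the boundary of a cube is very small. It can be carried by one new rod, whose area is at most proportional to that of the erased crack. We thus replace the small cracks by a finite network of sliding rods (Theorem \ref{th:transfer}). In the remaining cubes the displacement is replaced by finitely many sliding blocks and wheels.

Several ingredients have well-known relatives. Whitney coverings were used to remove small cracks in \cite{CCI}. That mollification respects a lower bound on the divergence is already exploited in \cite{CCF}. Our sliding blocks are essentially Raviart--Thomas fields \cite{RT}, and averaging fluxes over deformed surfaces is borrowed from \cite{CW}. Pushing a flux onto a lattice is in the spirit of the deformation theorem \cite{Fed} and of branched transport \cite{BCM}.

The unconstrained model needs no a priori bound on the displacements \cite{FS,CC}. The same networks show that the situation here is different. If the rods may slide arbitrarily far, they drain any amount of interpenetration at no cost, and the constraint disappears in the limit (Theorem \ref{th:loss}).

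\section{Preliminaries}

\subsection{Basic definitions and function spaces}

Cubes are closed and parallel to the axes, and $\lambda Q$ is the concentric dilation of $Q$. We write $m_Q=|Q|^{-1}\chi_Q\,dx$. Integer powers of $2$ are called dyadic numbers. By $N_r(S)$ we denote the closed $r$-neighborhood of $S$. We fix a standard mollifier $\varrho$ supported in the unit ball, and $\varrho_r$ are its rescalings.

A set is \emph{regular} if it is a finite union of compact subsets of $C^1$ hypersurfaces. For such a set $\Gamma$ we have \cite[3.2.39]{Fed}
\begin{equation}\label{eq:mink}
|N_r(\Gamma)|/(2r)\to\hn(\Gamma)\qquad\text{as }r\to0 .
\end{equation}

We refer to \cite{ACD,BCD,Tem} for $SBD$ and to \cite{DM} for $GSBD$. The exponent in $SBD^2$ and $GSBD^2$ means that $e(u)\in L^2$ and $\hn(J_u)<\infty$. For $u\in SBD$,
$$Eu=e(u)\,dx+[u]\odot\nu_u\,\hn\res J_u .$$
We distinguish the measure $\Div u=\tr Eu$ from its density $\dive u=\tr e(u)$. Let $\bar u(x)$ be the limit of the averages of $u$ on balls shrinking to $x$, where it exists. On a Lipschitz hypersurface, $\bar u$ is almost everywhere the mean of the two traces. Hence, if $[u]\cdot\nu_u\ge0$, the Gauss--Green formula gives
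\begin{equation}\label{eq:gauss}
\int_{\partial V}\bar u\cdot\nu\,d\hn\ge\int_V\dive u\,dx
\end{equation}
for Lipschitz domains $V$, and by addition for finite unions of boxes. Equality holds if $[u]\cdot\nu_u=0$.

\subsection{Korn inequality in SBD}

\begin{theorem}[{\cite[Theorem 4.1]{CCS}}]\label{th:korn}
Let $Q$ be a cube and $u\in SBD^2(Q)$. There are a set of finite perimeter $\omega\subset Q$ and $\hat u\in H^1(Q;\R^d)$ such that $\hat u=u$ a.e.\ in $Q\setminus\omega$ and
$$\hn(\partial^*\omega)+|\omega|^{\frac{d-1}{d}}\le C\hn(J_u),\qquad\|e(\hat u)\|_{L^2(Q)}\le C\|e(u)\|_{L^2(Q)} .$$
By scaling, $C$ depends only on $d$.
\end{theorem}

We always apply this to $u-Ax$, where $A$ is the mean of $e(u)$ on $Q$, and add $Ax$ back. The last inequality then becomes
\begin{equation}\label{eq:korn}
\|e(\hat u)-A\|_{L^2(Q)}\le C\|e(u)-A\|_{L^2(Q)} .
\end{equation}

\subsection{The cost of damaging a set}

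Let
$$\mathcal A_\eps(v;U)=\int_U\Big(\eps|\nabla v|^2+\frac{(1-v)^2}{4\eps}\Big)dx .$$
For compact $S$, let $\capa_\eps(S)$ be the infimum of $\mathcal A_\eps(v;\R^d)$ among all $v$ with $1-v\in H^1(\R^d;[0,1])$ and $v=0$ a.e.\ on $S$. This set function is monotone, and it is subadditive since we may take minima of competitors. Moreover $|S|\le4\eps\capa_\eps(S)$.

\begin{lemma}\label{lem:cap}
(i) If $\Gamma$ is regular and $a>0$, then
$$\limsup_{\eps\to0}\capa_\eps(N_{a\eps}(\Gamma))\le(1+\tfrac a2)\hn(\Gamma).$$
(ii) If $D$ is convex with diameter $r$, then $\capa_\eps(N_\eps(\partial D))\le C(r+\eps)^{d-1}$.

\noindent(iii) If $d\ge3$, $L$ is a segment of length $\ell$, and $s\le\eps/2$, then
$$\capa_\eps(N_s(L))\le C\,\frac{\eps^{d-2}(\ell+\eps)}{\log(\eps/s)} .$$
\end{lemma}

\begin{proof}
For (i), take $v=1-\exp(-(\dist(\cdot,\Gamma)-a\eps)^+/2\eps)$ and use \eqref{eq:mink}. For (ii), cover $\partial D$ by $C(1+r/\eps)^{d-1}$ balls of radius $\eps$. For (iii), take $v=\log(\dist(\cdot,L)/s)/\log(\eps/s)$, truncated to $[0,1]$. For $t\le\eps$ the set $\{\dist(\cdot,L)=t\}$ has area at most $Ct\eps^{d-3}(\ell+\eps)$, and the coarea formula gives the claim.
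\end{proof}

\section{The model and statement of the main results}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. Let $\psi_\pm:\sym\to[0,\infty)$ be convex and positively $2$-homogeneous, with $\psi=\psi_++\psi_-$ positive away from $0$. We assume that the cone $K=\{\psi_-=0\}$ is one of
$$K_+=\{\tr e\ge0\},\qquad K_0=\{\tr e=0\},\qquad K_s=\{e\text{ positive semidefinite}\}.$$
For instance, $\psi_-$ is a multiple of $((\tr e)^-)^2$ in \cite{AMM} and of $(\tr e)^2$ in \cite{LRC}. The spectral and no-tension models of \cite{MWH,FRC} lead to $K_s$.

Given $\eta_\eps\ge0$, we define for $u\in H^1(\Omega;\R^d)$ and $v\in H^1(\Omega;[0,1])$
$$F_\eps(u,v)=\int_\Omega\Big((v^2+\eta_\eps)\psi_+(e(u))+\psi_-(e(u))\Big)dx+\mathcal A_\eps(v;\Omega).$$
We denote the energy \eqref{eq:griffith} by $F(u)$.

A function $u\in SBD^2$ is \emph{admissible} if $[u]\odot\nu_u\in K$ holds $\hn$-a.e.\ on $J_u$. For $K_+$ this is \eqref{eq:noninter}. For $K_0$ it says that $[u]\cdot\nu_u=0$, and for $K_s$ that $[u]$ is a nonnegative multiple of $\nu_u$.

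\begin{theorem}\label{th:main}
Let $d\ge3$, $M>0$, and $\eta_\eps/\eps\to0$.
\begin{itemize}
\item[(i)] If $\eps\to0$, $|u_\eps|\le M$, and $F_\eps(u_\eps,v_\eps)$ is bounded, then a subsequence of $(u_\eps,v_\eps)$ converges in $L^2$. Every limit has the form $(u,1)$ with $u\in SBD^2(\Omega)$ admissible, and $F(u)\le\liminf F_\eps(u_\eps,v_\eps)$ along the converging subsequence.
\item[(ii)] For every admissible $u\in SBD^2(\Omega)$ with $|u|\le M$ there are $(u_\eps,v_\eps)\to(u,1)$ in $L^2$ with $|u_\eps|\le M$ and $F_\eps(u_\eps,v_\eps)\to F(u)$.
\end{itemize}
\end{theorem}

Thus, on $\{|u|\le M\}$, the functionals $F_\eps$ $\Gamma$-converge to Griffith's energy restricted to admissible displacements. In particular, after adding an $L^2$-continuous loading term, almost minimizers converge up to subsequences to minimizers of the constrained problem. Without the bound we have instead the following.

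\begin{theorem}\label{th:loss}
Let $d\ge3$, $K\in\{K_+,K_0\}$, and $\eta_\eps=O(\eps^{1+a})$ for some $a>0$. For every $u\in GSBD^2(\Omega)$, admissible or not, there are $(u_\eps,v_\eps)\to(u,1)$ in measure with $\limsup_{\eps\to0}F_\eps(u_\eps,v_\eps)\le F(u)$.
\end{theorem}

\begin{rem}
Our proof of Theorem \ref{th:main} for $K_s$ also works for $d=2$. We do not treat Dirichlet conditions, or other cones such as those of Drucker--Prager type.
\end{rem}

\section{Slip fields}

In this section we construct displacements which transport volume without storing elastic energy along the way.

\begin{definition}
A \emph{slip field} $z$ is a finite sum of fields $(Wx+b+\beta x)\chi_D$, where $W$ is skew, $b\in\R^d$, $\beta\in\R$, and $D$ is bounded and convex. The sets $D$ are its \emph{pieces}, and $S(z)$ is the union of their boundaries.
\end{definition}

Every slip field satisfies
\begin{equation}\label{eq:slip}
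e(z)=\tfrac1d(\dive z)\,{\rm Id}\qquad\text{a.e.}
\end{equation}
We refer to $\Div z$ as the \emph{charge} of $z$. By \eqref{eq:slip}, wherever the charges of several slip fields cancel, so do their strains.

\begin{lemma}\label{lem:face}
Let $G$ be a face of a cube $P$ and let $\alpha$ be an affine function on $G$. There is a slip field $z$ with at most $C$ pieces, all contained in $P$, such that
$$\Div z=\Big(\int_G\alpha\,d\hn\Big)m_P-\alpha\,\hn\res G,\qquad|z|\le C\max_G|\alpha| .$$
\end{lemma}

\begin{proof}
By scaling and symmetry let $P=[0,1]^d$ and $G=\{x_d=1\}$. For $\alpha=1$ take
$$z=\frac1d\Big(x+\sum_{k<d}\big(e_d\chi_{\{x_d>x_k\}}-e_k\chi_{\{x_k>x_d\}}\big)\Big)\chi_P .$$
The normal component is continuous across the planes $\{x_k=x_d\}$. It equals $1$ on $G$ and $0$ on the other faces.

For $\alpha=x_k-\frac12$ with $k<d$, take the rotation $(x_k-\frac12)e_d-(x_d-1)e_k$ on the half wheel $P\cap\{(x_k-\frac12)^2+(x_d-1)^2<\frac14\}$, and zero elsewhere. It is tangent to the boundary of the half wheel except on $G$, where its normal component is $\alpha$. The general case follows by linearity.
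\end{proof}

\begin{lemma}\label{lem:rod}
Let $P,P'$ be dyadic cubes with sides $r,r'$ and ${\rm diam}(P\cup P')\le\ell$. Let $s\le\min\{r,r'\}$ be dyadic. There is a slip field $z$, supported in the smallest box containing $P\cup P'$, with
$$\Div z=m_P-m_{P'},\qquad|z|\le Cs^{1-d}.$$
It is the sum of a \emph{rod} and two \emph{funnels}. The rod has at most $C\ell/s$ pieces of diameter at most $Cs$, lying within distance $Cs$ of at most $d$ segments of length at most $\ell$. The funnel in $P$ has at most $C$ pieces of diameter at most $C2^js$ for each $j\ge0$ with $2^js<r$, and likewise for $P'$.
\end{lemma}

\begin{proof}
If two cubes of side $s$ share a face, subtract the two fields given by Lemma \ref{lem:face} for $\alpha=s^{1-d}$. This moves a unit charge from one cube to the other. Choose dyadic cubes $P_0\subset P$ and $P_0'\subset P'$ of side $s$, and join them by a lattice path with at most $d$ straight portions. The sum of the moves along this path is the rod.

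Now let $P_0\subset P_1\subset\dots\subset P$ be the successive dyadic parents. The measure $m_{P_{j+1}}$ is the average of $m_{P''}$ over the children $P''$ of $P_{j+1}$. Hence $m_{P_{j+1}}-m_{P_j}$ is realized by at most $C$ moves at scale $2^js$ inside $P_{j+1}$. These fields are bounded by $C(2^js)^{1-d}$, which is summable in $j$. Their sum is the funnel in $P$. The same construction applies to $P'$.
\end{proof}

\section{Flux transfer in SBD}

The following result contains the main step in the construction of recovery sequences.

\begin{theorem}\label{th:transfer}
Let $d\ge3$ and $K\in\{K_+,K_0\}$. Let $u\in SBD^2(\R^d)$ be admissible, with compact support and $|u|\le M$. There is $C=C(d,M,u)$ with the following property. For every small dyadic $\sigma>0$ there is $\kappa\in(0,1)$ such that, for all small $\eps$, we find an admissible $\tilde u\in SBD^2(\R^d)$ and a compact set $S\supset J_{\tilde u}$ with
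\begin{align}\label{eq:transfer}
\begin{split}
(i)&\ \ |\tilde u|\le M+C\sigma,\\
(ii)&\ \ \|\tilde u-u\|_{L^1(\R^d)}+\|e(\tilde u)-e(u)\|_{L^2(\R^d)}\le C\sigma,\\
(iii)&\ \ \capa_\eps(N_{\kappa\eps}(S))\le\hn(J_u)+C\sigma .
\end{split}
\end{align}
\end{theorem}

\subsection{Proof of the flux transfer theorem}

We use parameters $\sigma,\theta,\kappa,\tau,\ell_0,\eps$. They are chosen in this order, each small in terms of the preceding ones. Constants $C$ depend on none of them unless indicated. After choosing $\tau$ we fix a regular set $\Gamma\subset J_u$ with $\hn(J_u\setminus\Gamma)\le\tau$.

Let
$$\ell(x)=c\min\{\ell_0,\ \sigma\eps+\dist(x,\Gamma)\},$$
and let $(Q_i)_i$ be the maximal dyadic cubes whose side $\ell_i$ is at most $\min_{Q_i}\ell$. If $c=c(d)$ is small, $\ell_i$ is comparable to $\ell$ on $100Q_i$, and $\ell_i\le2\ell_k$ whenever $100Q_i$ meets $100Q_k$. In particular the cubes $100Q_i$ have bounded overlap. Let $A_i$ be the mean of $e(u)$ on $10Q_i$ and set
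$$\mu_i=\hn(J_u\cap100Q_i),\qquad E_i=\|e(u)-A_i\|_{L^2(100Q_i)} .$$
We call $Q_i$ \emph{good} if $100Q_i\cap\Gamma=\emptyset$ and
\begin{equation}\label{eq:good}
\mu_i+\int_{100Q_i}|e(u)|^2dx\le\theta\ell_i^{d-1}.
\end{equation}
Otherwise it is \emph{bad}: of the \emph{first kind} if $100Q_i$ meets $\Gamma$, and of the \emph{second kind} if not. Cubes of the first kind have $\ell_i\le C\sigma\eps$ and lie in $N_{C\sigma\eps}(\Gamma)$.

Let $U$ be the union of the sets $100Q_i$ over all bad cubes. Then $|U|\le|N_{C\sigma\eps}(\Gamma)|+C\ell_0/\theta$. Approximating $e(u)$ in $L^2$ by continuous functions, we also see that $\sum_iE_i^2\to0$ as $\ell_0\to0$. For small $\ell_0$ and $\eps$ we therefore have
\begin{equation}\label{eq:small}
|U|+\int_U|e(u)|^2dx+\sum_iE_i^2\le\tau,\qquad
\sum_{\rm good}\mu_i+\theta\sum_{\rm second\ kind}\ell_i^{d-1}\le C\tau .
\end{equation}
By \eqref{eq:mink}, for $r\le c\ell_0/8$ there are at most $Cr^{1-d}$ cubes of side $r$. All sides are at least $c\sigma\eps/4$. Since $d\ge3$, for small $\eps$ the cubes within distance $1$ of ${\rm supp}\,u$ satisfy
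\begin{equation}\label{eq:count}
\eps^{d-2}\sum_i(\ell_i+\eps)\le C\sigma^{1-d}.
\end{equation}
All fields constructed below vanish on the other cubes.

Apply Theorem \ref{th:korn} on each $10Q_i$ to obtain $\omega_i$ and $\hat u_i$, and set $\omega=\bigcup_i\omega_i$. Let $L_i$ be the best $L^2(10Q_i)$-approximation of $\hat u_i$ by affine maps with strain $A_i$. Take a smooth partition of unity $(\varphi_i)_i$ subordinate to $(2Q_i)_i$ with $|\nabla\varphi_i|\le C/\ell_i$, and define
$$w=\sum\nolimits_i\varphi_iL_i .$$
We need two auxiliary results, whose proofs are deferred to Section \ref{sec:aux}.

\begin{lemma}\label{lem:local}
Let $Q_i$ be good. Let $\Pi$ be a hyperplane parallel to a coordinate hyperplane, and let $\Sigma$ be a graph over $\Pi$ with slope at most $1/(10d)$. Then
\begin{align*}
(i)&\ \ |w|\le M+\sigma\quad\text{and}\quad|\nabla w|\le C/\ell_i\quad\text{on }5Q_i,\\
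(ii)&\ \ \|e(w)-e(u)\|_{L^2(5Q_i)}+\ell_i^{-1/2}\|\hat u_i-w\|_{L^2(\Pi\cap5Q_i)}\le CE_i,\\
(iii)&\ \ \ell_i^{-1}\|u-w\|_{L^1(5Q_i)}+\int_{\Sigma\cap5Q_i}|\bar u-w|\,d\hn\le C\theta^{1/2}\ell_i^{d-1}.
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:slice}
For each good $Q_j$ there is a concentric cube $Q_j\subset Q_j'\subset2Q_j$ with the following properties. At $\hn$-a.e.\ point of $\partial Q_j'\setminus\omega$ we have $\bar u=\hat u_k$ for all $k$ for which $\hat u_k$ is defined there. Moreover, whenever $2Q_i$ meets $2Q_j$,
\begin{equation}\label{eq:slice}
\hn(\omega\cap\partial Q_j')\le C(\mu_i/\ell_i)^{\frac{d-1}{d-2}} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
\textit{Step 0 (Overview of the proof).} We replace $u$ by $w$ away from the bad cubes, and by constants on small cells near them. To restore admissibility we use the following observations.
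\begin{itemize}
\item[(O1)] By \eqref{eq:gauss}, the fluxes of $u$ out of any cell add up to an almost nonnegative number. It suffices to reproduce these fluxes by slip fields.
\item[(O2)] By \eqref{eq:slice}, the flux through $\omega$ fits into a rod of width about $(\mu_i/\ell_i)^{1/(d-2)}$. A rod of this width and of length $\ell_i$ has area about $\mu_i$.
\item[(O3)] The negative charge left in a cell is at most $C\mu_i^{d/(2d-2)}E_i$. A cube of surface area $\mu_i$ absorbs it with elastic energy $CE_i^2$.
\end{itemize}

\noindent\textit{Step I (Cells and hubs).} Let $Z\subset U$ be the union of the cubes $Q_j$ which meet $4Q_i$ for some bad $Q_i$. Divide each such $Q_j$ into cubes of side $\sigma^2\ell_j$, the \emph{fine cells}. A fine cell with a face on $\partial Z$ lies in a good cube.

The cubes not contained in $Z$ are good. Enumerate them and define the \emph{coarse cells}
$$V_i=Q_i'\setminus\Big(Z\cup\bigcup\nolimits_{k<i}Q_k'\Big).$$
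We call $V_i$ \emph{marginal} if $2Q_i$ meets $Z$. Up to null sets, the fine and coarse cells partition $\R^d$. An \emph{interface} is the common boundary of two cells, if it has positive area. The interface of $V_i$ and $V_k$ lies in $\partial Q_i'\cup\partial Q_k'$.

Each cell $V$ receives a dyadic cube $H_V$, its \emph{hub}. A fine cell is its own hub, and a marginal cell $V_i$ has hub $Q_i$. Let $h\in[\kappa\eps,2\kappa\eps)$ be dyadic. For the remaining cells $V_i$, let $r_i$ be the smallest dyadic number with
$$r_i\ge\max\{h,\mu_i^{1/(d-1)}\}.$$
Then $r_i\le\ell_i$, and we take as hub a dyadic subcube of $Q_i$ of side $r_i$. Different hubs do not overlap.

\smallskip
\noindent\textit{Step II (Fluxes between fine cells).} To preserve the bound $M$ we need fluxes which vary slowly. Choose cut-off functions $\chi_i$ between $2Q_i$ and $3Q_i$ with $|\nabla\chi_i|\le C/\ell_i$, and let
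$$t=\sigma\sum\nolimits_{\rm bad}\ell_i\chi_i,\qquad T_\xi(x)=x+t(x)\xi\quad\text{for }|\xi|\le1 .$$
Since $|\nabla t|\le C\sigma$, each $T_\xi$ is a diffeomorphism, and it is the identity outside the interior of $Z$. For an oriented union of faces $I$ we define
$$f(I)=\int\varrho(\xi)\int_{T_\xi(I)}\bar u\cdot\nu\,d\hn\,d\xi,\qquad
b(x)=\int\varrho(\xi)\,\bar u(T_\xi(x))\,d\xi .$$
Then $|b|\le M$, and a change of variables gives
$$\Big|f(I)-\int_Ib\cdot\nu\,d\hn\Big|\le C\sigma\hn(I).$$

For a fine cell $P\subset Q_j$ with center $x_P$, let $c_P=b(x_P)$ if $Q_j$ is bad and $c_P=w(x_P)$ if $Q_j$ is good. We claim that
\begin{equation}\label{eq:slow}
|f(I)-c_P\cdot\nu\,\hn(I)|\le C\sigma\hn(I)
\end{equation}
whenever $I$ is a face of $P$ or an interface of $P$ with another fine cell.

If $Q_j$ is bad, then $t\ge\sigma\ell_j$ on $Q_j$. So $|\nabla b|\le C/(\sigma\ell_j)$ there, and $|b-c_P|\le C\sigma$ on $P$. If $Q_j$ is good, Lemma \ref{lem:local}(i), and (iii) applied to the graphs $T_\xi(\Pi)$, give
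$$\int_I|b-c_P|\,d\hn\le C\theta^{1/2}\ell_j^{d-1}+C\sigma\hn(I).$$
As $\hn(I)\ge(\sigma^2\ell_j/2)^{d-1}$, the claim follows for small $\theta$.

Our first approximation is
$$y=w\chi_{\R^d\setminus Z}+\sum\nolimits_Pc_P\chi_P .$$
It satisfies $|y|\le M+\sigma$. Its divergence consists of $\dive w$ outside $Z$ and of surface charges on the faces of the fine cells.

\smallskip
\noindent\textit{Step III (Transfer of the charges).} We add four kinds of corrections to $y$.

(a) Let $I$ be the interface of two fine cells $P,P'$, with normal $\nu$ pointing out of $P$. It is a face of the smaller cell and carries the uniformly distributed charge
$$\big(f(I)-c_P\cdot\nu\,\hn(I)\big)+\big(c_{P'}\cdot\nu\,\hn(I)-f(I)\big).$$
By Lemmas \ref{lem:face} and \ref{lem:rod}, with $s$ the side of $I$, we move the first summand to $P$ and the second to $P'$. By \eqref{eq:slow} the fields used are bounded by $C\sigma$.

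(b) Let $G\subset\partial Z$ be a face of a fine cell $P$, with outer normal $\nu$. It carries the density $(w-c_P)\cdot\nu$. Let $a$ be the infinitesimal rigid motion whose gradient is the mean on $P$ of the skew part of $\nabla w$, and for which $\int_G(w-a)\,d\hn=0$. Let $\beta$ be affine, equal to $1$ on $G$ and to $0$ on the opposite face. We add
$$\zeta_G=\beta\,\big((w-a)\cdot\nu\big)\,\nu\,\chi_P .$$
This field has zero normal trace on the other faces of $P$. By Lemma \ref{lem:local}(i) and the Korn and Poincar\'e inequalities,
\begin{equation}\label{eq:zeta}
|\zeta_G|\le C\sigma,\qquad\|e(\zeta_G)\|_{L^2(P)}\le C\|e(w)\|_{L^2(P)} .
\end{equation}
The density left on $G$ is the affine function $(a-c_P)\cdot\nu$. It is bounded by $C\sigma$ and has integral $\int_G(w-c_P)\cdot\nu\,d\hn$. We move it to $P$ by Lemma \ref{lem:face}.

(c) Let $I$ be the interface of two cells $V,V'$, at least one of them coarse, with $\nu$ pointing out of $V$. Define
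$$\Phi_I=\int_{I\cap\omega}(\bar u-w)\cdot\nu\,d\hn\ \ \text{if both are coarse},\qquad
\Phi_I=\int_{I}(\bar u-w)\cdot\nu\,d\hn\ \ \text{otherwise}.$$
Using Lemma \ref{lem:rod} with a width $s_I$, we add a slip field with charge $\Phi_I(m_{H_V}-m_{H_{V'}})$.

If one of the cells is fine, $s_I$ is its side. The field is then bounded by $C(\sigma)\theta^{1/2}$ by Lemma \ref{lem:local}(iii). At most $C(\sigma)$ of these fields overlap at any point, so their sum is bounded by $\sigma$ for small $\theta$.

If both cells are coarse, $s_I$ is the smallest dyadic number with $s_I\ge\max\{h,(|\Phi_I|/\sigma)^{1/(d-1)}\}$. Let $i$ be the index of either cell. By \eqref{eq:slice} and \eqref{eq:good},
\begin{equation}\label{eq:flux}
|\Phi_I|\le C(\mu_i/\ell_i)^{\frac{d-1}{d-2}}\le C\theta^{\frac1{d-2}}\mu_i\le\sigma\mu_i .
\end{equation}
Hence $s_I$ does not exceed the side of either hub, and the field is bounded by $C\sigma$. The first inequality in \eqref{eq:flux} also gives
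\begin{equation}\label{eq:area}
\ell_is_I^{d-2}\le C\sigma^{-1}\mu_i\qquad\text{if }s_I>h .
\end{equation}

After (a)--(c) no surface charge is left. Note that $T_\xi$ is the identity on $\partial Z$, and that $c_P$ has zero flux through $\partial P$. Therefore the divergence of the corrected field is
$$(\dive w)\chi_{\R^d\setminus Z}+\sum\nolimits_G\dive\zeta_G+\sum\nolimits_Vq_V\,m_{H_V},$$
where $q_P=f(\partial P)$ for a fine cell, and $q_V=\sum_{I\subset\partial V}\Phi_I$ for a coarse cell, all normals pointing outwards. By \eqref{eq:slow} and the bounds in (c), we have $|q_V|\le C\sigma r^{d-1}$, where $r$ is the side of $H_V$.

(d) If $K=K_+$ and $q_V>0$, we move this charge uniformly onto a face of $H_V$ by Lemma \ref{lem:face}. The field used is bounded by $C\sigma$, and the charge becomes a crack opening. We set $\hat q_V=\min\{q_V,0\}$ if $K=K_+$, and $\hat q_V=q_V$ if $K=K_0$.

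Let $\tilde u$ be the resulting function. Let $S$ consist of the boundaries of all fine cells and of all pieces used in (a)--(d). The surface part of $\Div\tilde u$ is nonnegative, and vanishes if $K=K_0$. So $\tilde u$ is admissible.

The corrections add up to at most $C\sigma$ and are supported in a fixed bounded set. This gives \eqref{eq:transfer}(i). Together with Lemma \ref{lem:local}(iii) and $|Z|\le\tau$, it also gives the $L^1$ estimate in \eqref{eq:transfer}(ii).

\smallskip
\noindent\textit{Step IV (Estimate of the strain).} By \eqref{eq:slip},
\begin{equation}\label{eq:strain}
e(\tilde u)=e(w)\chi_{\R^d\setminus Z}+\sum\nolimits_Ge(\zeta_G)+\frac1d\sum\nolimits_V\frac{\hat q_V}{|H_V|}\chi_{H_V}\,{\rm Id}.
\end{equation}
We now bound $q_V$ from below. For $K=K_0$ the formula \eqref{eq:gauss} is an equality, and the same computations bound $|q_V|$.

For a fine cell, \eqref{eq:gauss} yields $q_P\ge\int\varrho(\xi)\int_{T_\xi(P)}\dive u\,dx\,d\xi$. Since $|T_\xi(P)|\le C|P|$ and $T_\xi(Z)=Z$, the Cauchy--Schwarz inequality gives
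$$\sum\nolimits_P\hat q_P^2/|P|\le C\int_Z|e(u)|^2dx .$$

For a marginal cell $V=V_i$, the number $q_V$ differs from $\int_{\partial V}(\bar u-w)\cdot\nu\,d\hn$ by integrals of $(\hat u_i-w)\cdot\nu$ over sets $I\setminus\omega$. These sets lie in at most $C$ hyperplanes. By \eqref{eq:gauss} and Lemma \ref{lem:local}(ii),
$$q_V\ge-C\ell_i^{d/2}E_i=-C|H_V|^{1/2}E_i .$$

For any other coarse cell $V=V_i$, Lemma \ref{lem:slice} gives
$$q_V=\int_{\partial V}(\bar u-\hat u_i)\cdot\nu\,d\hn+\int_{\partial V\cap\omega}(\hat u_i-w)\cdot\nu\,d\hn .$$
The function $u-\hat u_i$ is admissible, and its strain vanishes a.e.\ outside $\omega_i$. By \eqref{eq:gauss} and \eqref{eq:korn}, the first term is at least $-C|\omega_i|^{1/2}E_i$. By Lemma \ref{lem:local}(ii), the second is bounded in modulus by $C(\ell_i\hn(\partial V\cap\omega))^{1/2}E_i$. Now \eqref{eq:slice}, the bound $\mu_i\le\ell_i^{d-1}$, and $\frac{d-1}{d-2}\ge\frac d{d-1}$ imply
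$$|\omega_i|+\ell_i\hn(\partial V\cap\omega)\le C\mu_i^{\frac d{d-1}}\le C|H_V| .$$
So again $q_V\ge-C|H_V|^{1/2}E_i$.

Combining these bounds with \eqref{eq:strain}, \eqref{eq:zeta}, Lemma \ref{lem:local}(ii), and \eqref{eq:small}, we obtain $\|e(\tilde u)-e(u)\|_{L^2}^2\le C\tau$. This completes the proof of \eqref{eq:transfer}(ii).

\smallskip
\noindent\textit{Step V (Cost of the cracks).} We split $S$ into three parts and estimate the cost of their $\kappa\eps$-neighborhoods. By Lemma \ref{lem:cap}(ii), a piece of diameter at most $Cr$ with $r\ge h$ costs at most $C\kappa^{1-d}r^{d-1}$.

The first part consists of the boundaries of the fine cells, the pieces from (a) and (b), the fields in (c) involving a fine cell, and all funnels and fields from (d) inside fine or marginal hubs. Each of these lies within distance $C\ell_i$ of a bad cube $Q_i$ of comparable size. Those belonging to cubes of the first kind lie in $N_{C\sigma\eps}(\Gamma)$. By Lemma \ref{lem:cap}(i) they cost at most $(1+C\sigma)\hn(\Gamma)+o(1)$. Those belonging to a cube of the second kind cost at most $C(\sigma,\kappa)\ell_i^{d-1}$. By \eqref{eq:small} their total cost is at most $C(\sigma,\kappa)\tau/\theta$.

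The second part consists of the rods between coarse cells with $s_I>h$, and of the funnels and fields from (d) in the remaining hubs with $r_i>h$. For these hubs $r_i^{d-1}\le C\mu_i$. By \eqref{eq:area} and \eqref{eq:small}, this part costs at most
$$C\kappa^{1-d}\sigma^{-1}\sum\nolimits_{\rm good}\mu_i\le C(\sigma,\kappa)\tau .$$

The third part consists of the rods between coarse cells with $s_I=h$, and of the fields from (d) in hubs of side $h$. Such hubs contain no funnel. For each $i$ these objects lie within distance $C\kappa\eps$ of at most $C$ segments of length $C\ell_i$. By Lemma \ref{lem:cap}(iii) and \eqref{eq:count}, they cost at most $C\sigma^{1-d}/|\log\kappa|$ in total.

Choosing first $\kappa$ and then $\tau$ small, we obtain \eqref{eq:transfer}(iii).
\end{proof}

\subsection{Proof of the auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Consider any $k$ such that $2Q_k$ meets $5Q_i$. Then $10Q_k\subset100Q_i$. Theorem \ref{th:korn}, \eqref{eq:korn}, and the classical Korn inequality give $|\omega_k|\le C\theta\ell_i^d$ and
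\begin{equation}\label{eq:affine}
\|\nabla(\hat u_k-L_k)\|_{L^2(10Q_k)}+\ell_i^{-1}\|\hat u_k-L_k\|_{L^2(10Q_k)}\le CE_i .
\end{equation}
The set $10Q_k\cap10Q_i$ contains a cube of side comparable to $\ell_i$, and $\hat u_k=\hat u_i$ on at least half of it. Thus $|L_k-L_i|\le C\ell_i^{1-d/2}E_i$ on $10Q_i$. Consequently
\begin{equation}\label{eq:wL}
|w-L_i|+\ell_i|\nabla(w-L_i)|\le C\ell_i^{1-d/2}E_i\le C\theta^{1/2}\quad\text{on }5Q_i,
\end{equation}
where we used $E_i^2\le C\theta\ell_i^{d-1}$. Assertion (ii) follows from \eqref{eq:affine}, \eqref{eq:wL}, and the trace inequality in $H^1$.

By \eqref{eq:affine} and $|u|\le M$, the set $\{|L_i|>M+\sigma/2\}\cap10Q_i$ has measure at most $C\theta\sigma^{-2}\ell_i^d$. Suppose that it contains a point of $5Q_i$. By convexity of $|L_i|$ it then contains the intersection of $10Q_i$ with a half-space through that point. This is impossible for small $\theta$. So $|L_i|\le M+\sigma/2$ on $5Q_i$, whence $|\nabla L_i|\le C/\ell_i$. With \eqref{eq:wL} this proves (i).

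Finally, \eqref{eq:affine}, \eqref{eq:good}, and $|[u]|\le2M$ yield
$$\ell_i^{-1}\|u-L_i\|_{L^1(10Q_i)}+|E(u-L_i)|(10Q_i)\le C\theta^{1/2}\ell_i^{d-1}.$$
If $\Sigma$ meets $5Q_i$, it splits $10Q_i$ into two uniformly Lipschitz domains. The trace inequality in $BD$ \cite{Tem} on both of them, together with \eqref{eq:wL}, gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slice}]
Let $\mu$ be the area of $J_u$ in the union of those cubes $10Q_k$ which meet $2Q_j$. Then $\mu\le\mu_i$ whenever $2Q_i$ meets $2Q_j$. In particular $\mu\le\theta\ell_j^{d-1}$. By Theorem \ref{th:korn}, the set $\omega$ has volume at most $C\theta\ell_j^d$ and perimeter at most $C\mu$ in the interior of $2Q_j$.

Slice by hyperplanes parallel to the faces. For a set of $\lambda\in(1,2)$ of positive measure, the section of $\omega$ with each face of $\lambda Q_j$ has area at most $C\theta\ell_j^{d-1}$ and relative perimeter at most $C\mu/\ell_j$. For small $\theta$ it occupies less than half of the face. The relative isoperimetric inequality in dimension $d-1$ then gives \eqref{eq:slice} for $Q_j'=\lambda Q_j$. The assertion on $\bar u$ holds for almost every $\lambda$.
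\end{proof}

\section{Proof of the $\Gamma$-convergence result}

We first remove the boundary from the problem.

\begin{lemma}\label{lem:ext}
Let $u\in SBD^2(\Omega)$ with $|u|\le M$. There are compactly supported $u_n\in SBD^2(\R^d)$ with $|u_n|\le M$ such that $u_n\to u$ and $e(u_n)\to e(u)$ in $L^2(\Omega)$, and $\limsup\hn(J_{u_n})\le\hn(J_u)$. If $u$ is admissible, so is $u_n$. If $J_u$ is closed in $\Omega$ and contained in a regular set, then $J_{u_n}\subset\Gamma_n$ for regular sets with $\limsup\hn(\Gamma_n)\le\hn(J_u)$.
\end{lemma}

\begin{proof}
Cover $\partial\Omega$ by $N$ Lipschitz charts with inward directions $\xi_1,\dots,\xi_N$, and let $\xi_0=0$. Take a smooth partition of unity $\chi_0,\dots,\chi_N$ near $\overline\Omega$. We require that $\chi_0$ is compactly supported in $\Omega$, and that for $k\ge1$ the function $\chi_k$ is supported in the $k$-th chart within distance $\gamma$ of $\partial\Omega$.

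For small $t>0$ the function $\sum_k\chi_k\,u(\cdot+t\xi_k)$ is defined near $\overline\Omega$. Multiply it by a cut-off function equal to $1$ on $\overline\Omega$. As $K$ is a convex cone, admissibility is preserved. Since $\sum_k\nabla\chi_k=0$, the function and its strain converge in $L^2(\Omega)$ as $t\to0$.

The jump set is covered by translates of relatively closed portions of $J_u$, compactly contained in $\Omega$. Their total area is at most $\hn(J_u)+N\hn(J_u\cap N_{2\gamma}(\partial\Omega))$. We let $t\to0$ and then $\gamma\to0$.
\end{proof}

Next we record how a phase field is attached to a displacement. Let $u'$ be Lipschitz and $S'$ compact. Taking $v'$ almost optimal for $\capa_\eps(S')$ and using $|S'|\le4\eps\capa_\eps(S')$, we find
\begin{align}\label{eq:attach}
\begin{split}
F_\eps(u',v')\le{}&\int_\Omega\psi_-(e(u'))\,dx+(1+\eta_\eps)\int_{\Omega\setminus S'}\psi_+(e(u'))\,dx\\
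&+\big(1+C\eps\eta_\eps\|\nabla u'\|_\infty^2\big)\capa_\eps(S')+\eps .
\end{split}
\end{align}
Moreover, $\psi_-^{1/2}$ is sublinear, so $\psi_-(e+k)\le\psi_-(e)$ for all $k\in K$. By Jensen's inequality, every admissible $u$ therefore satisfies
\begin{equation}\label{eq:jensen}
\psi_-(e(u*\varrho_r))\le\psi_-(e(u))*\varrho_r .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textit{Step 1 (Compactness and lower bound).} This part is standard. The bulk integrand of $F_\eps$ is at least $\psi(v\,e(u))\ge cv^2|e(u)|^2$. So the compactness and lower bound arguments for the unconstrained functional apply \cite{Ch}. Along a subsequence, $(u_\eps,v_\eps)\to(u,1)$ in $L^2$ with $u\in SBD^2(\Omega)$, and
$$v_\eps e(u_\eps)\rightharpoonup e(u)\ \text{ in }L^2,\qquad\hn(J_u)\le\liminf\mathcal A_\eps(v_\eps;\Omega).$$
The weak convergence follows from \cite{BCD}, applied to $u_\eps\chi_{\{v_\eps>t_\eps\}}$ for levels $t_\eps\in(\frac14,\frac12)$ chosen by the coarea formula. The convexity of $\psi$ now gives the lower bound.

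Let $\Lambda$ be a linear form with $\Lambda\le\psi_-^{1/2}$. Then $\Lambda(e(u_\eps))$ is bounded above by a sequence which is bounded in $L^2$. Hence $\Lambda(Eu)\le g\,dx$ for some $g\in L^2$, and so $\Lambda([u]\odot\nu_u)\le0$ a.e.\ on $J_u$. Since $\psi_-^{1/2}$ is the supremum of countably many such forms, $u$ is admissible. This proves (i).

For (ii) it remains to prove an upper bound. The $\Gamma$-upper limit is lower semicontinuous. By Lemma \ref{lem:ext} we may thus assume that $u\in SBD^2(\R^d)$ is admissible and compactly supported. It suffices to reach the value $\int_\Omega\psi(e(u))\,dx+\hn(J_u)$ up to an error $C\sigma$, with displacements at $L^1$-distance $C\sigma+o(1)$ from $u$.

\smallskip
\noindent\textit{Step 2 (Upper bound for $K_+$ and $K_0$).} Take $\kappa$, $\tilde u$, and $S$ from Theorem \ref{th:transfer}. Let
$$u'=\tilde u*\varrho_{\kappa\eps},\qquad S'=N_{\kappa\eps}(S).$$
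Outside $S'$ we have $e(u')=e(\tilde u)*\varrho_{\kappa\eps}$. Also $\eps\eta_\eps\|\nabla u'\|_\infty^2\le C\kappa^{-2}\eta_\eps/\eps\to0$. Therefore \eqref{eq:attach}, \eqref{eq:jensen}, and \eqref{eq:transfer} give
$$F_\eps(u',v')\le\int_\Omega\psi(e(u))\,dx+\hn(J_u)+C\sigma+o(1).$$
Multiplying $u'$ by $M/(M+C\sigma)$ restores the bound $M$ and does not increase the energy.

\smallskip
\noindent\textit{Step 3 (Upper bound for $K_s$).} Here mollification suffices. Let $\delta=\sigma\eps$ and $u'=u*\varrho_\delta$. Choose a regular set $\Gamma\subset J_u$ with $\hn(J_u\setminus\Gamma)\le\sigma^d$.

Let $S'$ be the union of those cubes $Q$ of the grid $\delta\mathbb Z^d$ for which $10Q$ meets $\Gamma$ or $\hn(J_u\cap10Q)>\theta\delta^{d-1}$. Here $\theta=\theta(d)$ is small. By Lemma \ref{lem:cap}(i),(ii),
$$\capa_\eps(S')\le\hn(J_u)+C\sigma+o(1).$$

For any other cube $Q$, apply Theorem \ref{th:korn} on $10Q$. Let $p=u-\hat u$ and $E_Q=\|e(u)-A\|_{L^2(10Q)}$. The jump part of $Ep$ is positive semidefinite. By slicing \cite{ACD}, for a.e.\ pair $x,x'$ and $\xi=(x-x')/|x-x'|$,
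$$(p(x)-p(x'))\cdot\xi\ge-\int_{[x',x]}|e(p)|\,d\mathcal H^1 .$$
For $x\in3Q$ we average over all $x'\notin\omega$ with $\delta<|x-x'|<2\delta$ and $\xi\cdot p(x)\le-\frac12|p(x)|$. For small $\theta$ these points have measure at least $c\delta^d$, and $p$ vanishes at almost all of them. We obtain
$$|p(x)|\le C\int_{10Q}|e(p)(x'')|\,|x-x''|^{1-d}\,dx'' .$$
Hence $\|p\|_{L^1(3Q)}\le C\delta^{1+d/2}E_Q$, and so $\|e(p*\varrho_\delta)\|_{L^2(Q)}\le CE_Q$. With \eqref{eq:korn} we get $\|e(u')-e(u)\|_{L^2(Q)}\le CE_Q$.

Since $\sum_QE_Q^2\to0$, it follows that $\|e(u')-e(u)\|_{L^2(\R^d\setminus S')}\to0$. We have $|u'|\le M$ and $|\nabla u'|\le C/\delta$, and we conclude by \eqref{eq:attach} and \eqref{eq:jensen}.
\end{proof}

\section{Loss of the constraint for unbounded displacements}

\begin{proof}[Proof of Theorem \ref{th:loss}]
By \cite[Theorem 1.1]{CC}, $u$ is a limit in measure of bounded $SBV$ functions whose jump sets are closed in $\Omega$ and contained in regular sets. Their strains converge in $L^2$, and the areas of their jump sets converge. By Lemma \ref{lem:ext} we may therefore assume that $u\in SBD^2(\R^d)$ is bounded and compactly supported, and that $J_u$ lies in a regular set $\Gamma$. It suffices to reach $\int_\Omega\psi(e(u))\,dx+\hn(\Gamma)$ up to $C\sigma$. Constants may depend on $u$ and $\Gamma$.

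Fix dyadic numbers $\delta\in(\sigma\eps/2,\sigma\eps]$ and $\gamma\in(\frac12|\log\eps|^{-2},|\log\eps|^{-2}]$. The unwanted part of $\Div(u*\varrho_\delta)$ is
$$g=\big([u]\cdot\nu_u\,\hn\res J_u\big)*\varrho_\delta,\qquad|g|\le C/\delta .$$
For a dyadic cube $R$ of side $r\in[\delta,1]$ put $q_R=\int_Rg\,dx$. Since $\Gamma$ is regular, $|q_R|\le Cr^{d-1}$, and at most $Cr^{1-d}$ cubes of side $r$ meet the support of $g$.

In each cube $R$ of side $\delta$, integrating in one variable after another produces a field $\zeta_R$ supported in $R$ with
$$|\zeta_R|\le C,\qquad\Div\zeta_R=q_Rm_R-g\chi_R .$$
Let $H_R=R$ if $r=\delta$, and let $H_R$ be a dyadic subcube of side $\gamma r$ otherwise. By Lemma \ref{lem:rod} with $s=\gamma r$, move the charge $q_R$ from $H_R$ to the hub of the parent of $R$. For $r=1$, move it instead to a cube of side $\gamma$ outside $N_1(\Omega)$.

Let $z$ be the sum of these slip fields and set
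$$\tilde u=u*\varrho_\delta+\sum\nolimits_R\zeta_R+z,\qquad u'=\tilde u*\varrho_{\gamma\delta},\qquad
S'=N_{C\delta}(\Gamma)\cup N_{\gamma\delta}(S(z)).$$
Near $\overline\Omega$ we have $\Div\tilde u=(\dive u)*\varrho_\delta$. By \eqref{eq:slip}, $e(u')=e(u)*\varrho_\delta*\varrho_{\gamma\delta}$ in $\Omega\setminus S'$. For the two cones considered, $\psi_-$ depends only on the trace. Hence the upper limit of the two integrals in \eqref{eq:attach} is at most $\int_\Omega\psi(e(u))\,dx$.

The support of $z$ has measure at most $C(\delta+\gamma^{d-1})$, so $u'\to u$ in measure. There are at most $C|\log\eps|$ levels, and thus $|\tilde u|\le C\gamma^{1-d}|\log\eps|$. Consequently $\eps\eta_\eps\|\nabla u'\|_\infty^2$ is at most $C(\sigma)\eta_\eps/\eps$ times a power of $|\log\eps|$, and it tends to zero.

It remains to estimate $\capa_\eps(S')$. The set $N_{C\delta}(\Gamma)$ contains the transfers of level $r=\delta$ and costs at most $(1+C\sigma)\hn(\Gamma)+o(1)$. Let $C_0$ be a large constant.

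A level with $\gamma r\ge\eps/C_0$ costs at most $Cr^{1-d}\,r(\gamma r)^{d-2}=C\gamma^{d-2}$ by Lemma \ref{lem:cap}(ii). These levels contribute at most $C\gamma^{d-2}|\log\eps|\to0$.

A level $r=2^k\delta$ with $k\ge1$ and $\gamma r<\eps/C_0$ costs, by Lemma \ref{lem:cap}(iii), at most
$$Cr^{1-d}\,\frac{\eps^{d-2}(r+\eps)}{\log(\eps/(C\gamma r))}\le\frac{C(\sigma)\,2^{-k}}{\log(\eps/(C\gamma r))}.$$
For fixed $k$ this tends to zero, and it is bounded by $C(\sigma)2^{-k}$. So the sum over $k$ tends to zero, and \eqref{eq:attach} concludes the proof.
\end{proof}

\end{document}
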